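\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\usepackage[mathscr]{euscript}

\theoremstyle{definition}
\newtheorem{dfn}{Definition}[section]
\theoremstyle{plain}
\newtheorem{prp}[dfn]{Proposition}
\newtheorem{lmm}[dfn]{Lemma}
\newtheorem{crl}[dfn]{Corollary}
\newtheorem{ass}[dfn]{Assumption}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\numberwithin{equation}{section}

\newcommand{\sB}{\mathscr B}\newcommand{\sC}{\mathscr C}
\newcommand{\sD}{\mathscr D}\newcommand{\sE}{\mathscr E}
\newcommand{\sF}{\mathscr F}\newcommand{\sH}{\mathscr H}
\newcommand{\sL}{\mathscr L}\newcommand{\sP}{\mathscr P}
\newcommand{\sQ}{\mathscr Q}\newcommand{\sV}{\mathscr V}
\newcommand{\sY}{\mathscr Y}\newcommand{\RW}{\mathscr{RW}}
\newcommand{\PP}{\mathscr{PP}}
\newcommand{\cO}{\mathcal O}\newcommand{\cI}{\mathcal I}
\newcommand{\CC}{\mathbb C}\newcommand{\ZZ}{\mathbb Z}
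\newcommand{\QQ}{\mathbb Q}\newcommand{\Af}{\mathbb A}
\newcommand{\Gm}{\mathbb G_m}\newcommand{\fu}{\mathfrak u}
\newcommand{\one}{\mathbf 1}
\newcommand{\MF}{\mathrm{MF}}\newcommand{\IC}{\mathrm{IndCoh}}
\newcommand{\Hom}{\mathrm{Hom}}\newcommand{\End}{\mathrm{End}}
\newcommand{\Aut}{\mathrm{Aut}}\newcommand{\Span}{\mathrm{Span}}
\newcommand{\Sp}{\mathrm{Sp}}\newcommand{\GL}{\mathrm{GL}}
\newcommand{\dR}{\mathrm{dR}}\newcommand{\red}{\mathrm{red}}
\newcommand{\ev}{\mathrm{ev}}\newcommand{\id}{\mathrm{id}}
\newcommand{\adm}{\mathrm{adm}}

\title{The Rozansky--Witten $3$-category of symplectic varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Kapustin, Rozansky and Saulina predicted a symmetric monoidal $3$-category whose objects are symplectic manifolds, whose $1$-morphisms come from Lagrangian correspondences, and whose $2$-morphisms are locally matrix factorizations. We construct it, as an $(\infty,3)$-category, for smooth complex symplectic varieties. No polarization or exactness is assumed. Varieties and correspondences enter together with gluing data, which we call quantizations. We prove that a variety has a quantization if and only if its second Chern class, evaluated on integral cycles, is a square modulo $2$. In particular K3 surfaces, their Hilbert squares and symplectic abelian varieties are objects.
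\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation}

\subsubsection{The conjecture}

Rozansky and Witten \cite{RW} attached a three-dimensional topological sigma model to a holomorphic symplectic manifold. From an analysis of its boundary conditions and defects, Kapustin, Rozansky and Saulina \cite{KRS,KR} concluded that these models should be the objects of a symmetric monoidal $3$-category. Following Riva's summary in \cite{R1}, one asks for three things.
\begin{enumerate}[label=(\alph*)]
\item Objects are symplectic manifolds, and Lagrangian correspondences give $1$-morphisms. The tensor product is the cartesian product and the dual of $(X,\omega)$ is $\overline X=(X,-\omega)$.
\item The $2$-morphisms between two Lagrangians form a category that is local on their intersection. For the graphs of $dW_1$ and $dW_2$ in a cotangent bundle it consists of the matrix factorizations of $W_2-W_1$. In general it is glued from categories of this kind.
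\item Correspondences compose by fibre product, and $2$-morphisms compose by a push-pull formula.
\end{enumerate}

\subsubsection{Earlier constructions}

The models in the literature each give up part of this list. The iterated Lagrangian correspondences of Calaque, Haugseng and Scheimbauer \cite{CHS} allow all targets but have no linear categories of $2$-morphisms. Riva's $3$-category $\mathscr{CRW}$ \cite{R1,R2} supplies linear categories, namely quasicoherent sheaves on derived intersections. These differ from matrix factorizations already for $T^*\Af^1$, and removing the difference is left open in \cite{R1}.

Other models keep matrix factorizations and restrict the targets. Brunner, Carqueville and Roggenkamp \cite{BCR} treat a $2$-categorical truncation for affine spaces. Ben-Zvi and Nadler \cite{BZN}, building on work of Stefanich, propose a $2$-category for cotangent bundles, their open subsets and Hamiltonian reductions of these; see also \cite{GaH}. Yiu \cite{Yiu} gives another model for cotangent bundles, and explains that both approaches stop there because there is no algebraic Darboux theorem. Even a single category in (b) is delicate: the gluing of matrix factorizations by Hennion, Holstein and Robalo \cite{HHR} holds only up to isotopy.

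\subsection{Main results}

We work with smooth algebraic varieties over $\CC$. We first construct a sheaf $\sQ$ of symmetric monoidal $(\infty,3)$-categories, a formal version of the affine model of \cite{KR}. Each object of $\sQ$ has an underlying bundle of formal symplectic discs. A symplectic variety $X$ is itself such a bundle over its de Rham prestack $X_\dR$, and a \emph{quantization} of $X$ is an object of $\sQ(X_\dR)$ with this underlying bundle. Quantizations of Lagrangian correspondences are defined in the same way (Definition \ref{dfn:quant}).

\begin{mainthm}\label{thm:A}
There is a symmetric monoidal $(\infty,3)$-category $\RW$ with the following properties.
\begin{enumerate}[label=(\alph*$'$)]
\item The objects are the quantized symplectic varieties, and the $1$-morphisms are the composites of quantized Lagrangian correspondences. The tensor product $\odot$ lies over the product of varieties. Every object $X$ has a dual $X^\vee$, which lies over $\overline X$, so that $\RW(X,Y)\simeq\RW(*,X^\vee\odot Y)$.
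\item Two $1$-morphisms $L_1,L_2:X\to Y$ determine an \'etale sheaf $\sH$ of $2$-periodic categories on $Z=L_1\times_{X\times Y}L_2$. Locally $\sH$ is the category of matrix factorizations of a function on a smooth formal scheme with critical locus $Z$. The $2$-morphisms $L_1\Rightarrow L_2$ are the sections of $\sH$ whose support is proper over $L_1$; this means all sections if $L_2\to X\times Y$ is proper. Cotangent bundles and graphs of exact forms have canonical quantizations, and for functions $W_1,W_2$ on a variety $M$,
\begin{equation}\label{eq:cot}
\Hom_{\RW(*,T^*M)}(L_{dW_1},L_{dW_2})\simeq\bigoplus_{c\in\CC}\MF(M,W_2-W_1-c).
\end{equation}
\item The composite of $L:X\to Y$ and $L':Y\to Y'$ lies over $L\times_YL'$, and is a quantization of this correspondence when the fibre product is transverse. The $2$-morphisms compose by the push-pull formula \eqref{eq:pushpull}.
\end{enumerate}
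\end{mainthm}

The next theorem says exactly which varieties occur.

\begin{mainthm}\label{thm:B}
A symplectic variety $X$ has a quantization if and only if there is a class $x\in H^2(X,\ZZ/2)$ such that
\begin{equation}\label{eq:anomaly}
\langle c_2(X)+x^2,\sigma\rangle=0\in\ZZ/2\qquad\text{for all }\sigma\in H_4(X,\ZZ).
\end{equation}
\end{mainthm}

The condition holds for every symplectic surface, for Hilbert squares of K3 surfaces, and whenever $TX$ has a Lagrangian subbundle. It can fail (Section \ref{sec:examples}). The proof singles out a class of quantizations that we call \emph{even}. Each has an invariant $x\in H^2(X,\ZZ/2)$, and the invariants that occur are the solutions of \eqref{eq:anomaly}.

\begin{mainthm}\label{thm:C}
A Lagrangian correspondence $L$ between quantized varieties can be quantized \'etale locally on $L$. The successive obstructions to a global quantization are classes
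\[
o_1\in H^1(L,\ZZ/2),\quad o_2\in H^2(L,\ZZ/2),\quad o_3\in H^3(L,\Gm),\quad o_i\in H^i(L,\cO_L)
\]
with $i\geq5$ odd. For a Lagrangian in an evenly quantized variety with invariant $x$, we have $o_1=0$ and $o_2=c_1(L)+x|_L$.
\end{mainthm}

We do not treat non-algebraic manifolds or stacks, and the necessity in Theorem \ref{thm:B} concerns gluing in the \'etale topology. We do not compute $o_3$. We also do not know whether the coherent classes $o_i$ can be nonzero; they are absent when $L$ is affine or has dimension at most $4$.

\subsubsection{Aside: why the gluing works}

Three difficulties arise. First, there are no algebraic Darboux charts. We use formal charts at all points at once, which is what working over $X_\dR$ means.

Second, a generating function is determined by its Lagrangian only up to a constant. If $\omega$ is not exact, the constants cannot be chosen consistently. We therefore take generating functions modulo constants and let each $2$-morphism carry a choice of constant. Over a Lagrangian intersection this choice turns out to exist and to be unique.

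Third, periodicity gives the automorphism space of a chart infinitely many homotopy groups, and so there are infinitely many obstructions to gluing. The higher ones have degree $2j+4$ and weight $2j$ under dilation of the chart. The cohomology of formal symplectomorphisms vanishes when the degree exceeds the weight, and only \eqref{eq:anomaly} survives.

\subsubsection{Connections to other work}

The local model and its Legendre transforms come from \cite{KR}, the calculus of generating functions from H\"ormander \cite{Ho}, and the definition of matrix factorizations from Preygel \cite{Pr}. Riva \cite{R1} suggested that better local systems on spans should lead to the true $3$-category. Our construction follows that suggestion, using Haugseng's spans \cite{Hau}. Gluing quantized canonical transformations is the method of Kashiwara and Polesello--Schapira \cite{Kas,PS} one categorical level lower, and our use of formal geometry parallels \cite{BK}. Matrix factorizations over de Rham prestacks appear in \cite{HHR}. The cohomology of formal Hamiltonian vector fields entered Rozansky--Witten theory through Kontsevich and Kapranov \cite{Kon,Kap}. Conditions on $c_2$ modulo $2$ are known from Coulomb branches of non-cotangent type \cite{BDFRT,Te}; Teleman's asks for a square root, as in \eqref{eq:anomaly}.

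\subsection{Summary of the paper}

Section \ref{sec:local} constructs $\sQ$ and computes its equivalences. Section \ref{sec:global} constructs $\RW$ and proves Theorem \ref{thm:A}. Section \ref{sec:exist} proves Theorems \ref{thm:B} and \ref{thm:C}. Appendix \ref{sec:app} contains the categorical tools, including the form of the push-pull construction that we need.

\subsection{Notation}

\begin{itemize}
\item A $k$-category is an $(\infty,k)$-category. We write $\one$ for a unit object and $1_K$ for the identity of a $1$-morphism $K$.
\item Schemes are separated and of finite type over $\CC$. Varieties are smooth and equidimensional. We have $T_\dR(S)=T(S_\red)$.
\item $\sF$ is the category of affine formal schemes that are locally completions of varieties along closed subsets, with the \'etale topology. Sheaves on $\sF$ are hypercomplete, and ``locally'' means \'etale locally.
\item A function is \emph{small} if it vanishes on the reduced scheme. Small functions on $Y$ form the connective spectrum $\cI(Y)=\mathrm{Map}(Y,\widehat{\mathbb G}_a)$, which is discrete for $Y\in\sF$.
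\item $D^m$ is the completion of $\Af^m$ at the origin. A \emph{disc} over $S$ is $S\times D^m$. Products of objects over $S$ are taken over $S$.
\item If $U$ is a disc with coordinates $q_1,\dots,q_n$, then $V$ is the disc with coordinates $(q,p)$ and relative symplectic form $\sum dp_i\wedge dq_i$. The sheaf of symplectic automorphisms of $V$ is $G$. It includes the translations by small functions.
\end{itemize}

\section{Construction of the local model}\label{sec:local}

In this section we build $\sQ$ from a push-pull category of formal Landau--Ginzburg models. We then show that its equivalences are governed by formal symplectic geometry.

\subsection{Matrix factorizations}

We use ind-coherent sheaves on inf-schemes. This class contains derived schemes, formal completions and de Rham prestacks, and is closed under fibre products. We need the following facts \cite[Volume II, Chapters 2--3]{GR}; for hyperdescent see \cite[Section 2]{HHR}.
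\begin{enumerate}[label=(I\arabic*)]
\item $\IC(Y)$ is presentably symmetric monoidal with unit $\omega_Y$, and is linear over the functions on $Y$. The pullbacks $g^!$ are continuous and monoidal. The functor $\IC$ takes colimits of prestacks to limits and satisfies \'etale hyperdescent.
\item If $g$ is proper on reduced schemes, then $g^!$ has a left adjoint $g_*$ satisfying base change and the projection formula.
\item For $Y=\mathrm{Spf}\,A\in\sF$, the monoidal category $\IC(Y)$ is that of complete $A$-modules.
\end{enumerate}

Let $W$ be a function on an inf-scheme $Y$, with derived zero locus $Y_W$. The group $\Omega=0\times_{\Af^1}0$ acts on $Y_W$. Under convolution, $\IC(\Omega)$ is the category of modules over $\CC[\beta]$, where $\beta$ has cohomological degree $2$.

\begin{dfn}
$\MF(Y,W)\subseteq\IC(Y_W)$ is the full subcategory on which $\beta$ acts invertibly. It is also the localization given by $E\mapsto E[\beta^{-1}]$.
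\end{dfn}

For a variety $Y$ this is the ind-completion of the usual $2$-periodic category of matrix factorizations \cite{Pr}. For the completion of a variety along a closed subset it consists of the objects supported on that subset. Pullbacks and pushforwards commute with $\beta$, so they act on $\MF$, and descent, base change and the projection formula carry over. There is a product
\[
\otimes:\MF(Y,W)\times\MF(Y,W')\to\MF(Y,W+W'),
\]
given by tensoring on $Y_W\times_YY_{W'}$ and pushing forward. If $Y_W$ is a classical affine scheme, its perfect complexes become zero in $\MF$, since their Ext algebras are bounded.

\begin{lmm}\label{lmm:der}
Let $Y\in\sF$ and let $\xi$ be a vector field on $Y$. Then $\xi(W)$ acts by zero on every $E\in\MF(Y,W)$.
\end{lmm}

\begin{proof}
Let $\pi,\phi:Y\times D^1\to Y$ be the projection and the flow of $\xi$. Let $t$ be the coordinate of $D^1$ and $i$ the inclusion of $\{t=0\}$. Then $\phi^*W=\pi^*W+ta$ with $a|_{t=0}=\xi(W)$. On the curve $\{ta=0\}\subset\Af^2$, multiplication by $a$ on $\cO/(t)$ factors through $\cO/(ta)$, so it vanishes in $\MF(\Af^2,ta)$. By base change, $a$ acts by zero on $i_*\omega_Y\in\MF(Y\times D^1,ta)$. Hence it acts by zero on $\pi^!E\otimes i_*\omega_Y\simeq i_*E$. Now apply $\phi_*$.
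\end{proof}

\begin{lmm}\label{lmm:pic}
Let $Y=\mathrm{Spf}\,A\in\sF$. The unit $1$ of $\MF(Y,0)$ has $\pi_*\End(1)=A[\beta^{\pm1}]$. If $c$ is small and $E\in\MF(Y,c)$ has a $\otimes$-inverse in $\MF(Y,-c)$, then $c=0$ and $E$ is locally $1$ or $1[1]$.
\end{lmm}

\begin{proof}
By (I3), $\MF(Y,0)$ is the category of complete $A[\beta^{\pm1}]$-modules, which gives the first claim. If $E$ is invertible then $\pi_0\End(E)=A$. Lemma \ref{lmm:der} gives $dc=0$, and so $c=0$.

Let $f_1,\dots,f_r$ generate an ideal of definition. The Koszul object $1/(f)$ is a compact generator. Thus $E/(f)=E\otimes1/(f)$ is compact and has finitely generated homotopy. Since $E$ is complete, induction on $r$ and Nakayama's lemma show that $\pi_*E$ is finitely generated.

Localize at a closed point with regular parameters $y_i$. The fibre $E/(y)$ is invertible over $\CC[\beta^{\pm1}]$, so after a shift it is even of rank one. Removing the $y_i$ one at a time, Nakayama's lemma shows that $\pi_*E$ is even and that $y$ is a regular sequence on it. Hence it is free of rank one near the point.
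\end{proof}

\subsection{The $3$-category of generating functions}

\subsubsection{Spans with a potential}

Fix $S\in\sF$. Let $\sC_S$ be the category of inf-schemes $Y\to S$ with $Y_\red=S_\red$, and declare all of its maps proper. Put
\[
\sP_S(Y)=B\big(\cI(Y)/\cI(S)\big),\qquad\sL_S(Y)=\sP_S(Y)\times B^2\IC(Y).
\]
Here the quotient is a cofibre, and $B^2\IC(Y)$ is the $3$-category with one object, one $1$-morphism, and $\IC(Y)$ as its category of $2$-morphisms. Assumption \ref{ass:pp} holds by (I2), so Proposition \ref{prp:pp} gives a symmetric monoidal $3$-category $\PP(\sC_S;\sL_S)$.

A $1$-morphism in it is a span $U\leftarrow Y\to U'$ with a small function $W$ on $Y$, defined modulo $\cI(S)$. Functions add under composition and tensor product. For two parallel $1$-morphisms put $Y_{12}=Y_1\times_{U\times U'}Y_2$. A label on $T\to Y_{12}$, in the sense of the appendix, is an element $c\in\cI(S)$ together with a lift of $T$ to the zero locus of $W_2-W_1-c$. For each $c$ this zero locus is the terminal labelled object. So the category of $2$-morphisms is the disjoint union over $c$ of the categories $\IC$ of these loci. The identity of $(Y,W)$ is the pushforward of $\omega_Y$ along the diagonal.

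Tensoring with $2$-endomorphisms of $\id_\one$ induces the convolution action of $\IC(\Omega)$. Mark the $3$-morphisms that become invertible after tensoring with $\CC[\beta^{\pm1}]$. By the interchange law this class is closed under all compositions and tensor products. Lemma \ref{lmm:loc} gives a symmetric monoidal $3$-category $\sD(S)$ in which
\begin{equation}\label{eq:hom}
\Hom\big((Y_1,W_1),(Y_2,W_2)\big)=\coprod_{c\in\cI(S)}\MF(Y_{12},W_2-W_1-c).
\end{equation}
Compositions are given by pulling back, tensoring and pushing forward. The construction is natural in $S$, and restriction acts on \eqref{eq:hom} by $!$-pullback.

The following is Kn\"orrer periodicity \cite{Kn} in this language. Regard $(D^2,xy)$ as a $1$-morphism $\one\to\one$. The dualizing sheaves of the axes $\{x=0\}$ and $\{y=0\}$ define $2$-morphisms $A_x,A_y:\id_\one\Rightarrow(D^2,xy)$.

\begin{lmm}\label{lmm:kn}
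$A_x$ is invertible and $A_y\simeq A_x[1]$. In particular $(D^1,\theta^2)$ is invertible, with square $\id_\one$.
\end{lmm}

\begin{proof}
We may take $S$ to be a point and compute before completing. The sequence $0\to\cO/(x)\to\cO/(xy)\to\cO/(y)\to0$ gives $A_y\simeq A_x[1]$.

Let $A_y'$ be $A_y$ read in the opposite direction. The axes meet transversally in one point, so $A_y'\circ A_x$ is the identity. The composite $A_x\circ A_y'$ and the identity of $(D^2,xy)$ are both dualizing sheaves of planes in the quadric $x_1y_1=x_2y_2$. Two planes from different rulings make up a hyperplane section, whose structure sheaf is perfect. As above, their sheaves then agree in $\MF$ up to a shift. The same follows for any two planes. Thus $A_x\circ A_y'$ is invertible as well.
\end{proof}

\subsubsection{Completing in the cotangent directions}

In $\sD(S)$ a disc $U$ stands for its whole cotangent bundle, whereas we want it to stand for the formal disc $V$. One more localization arranges this.

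\begin{dfn}
A $1$-morphism $U\leftarrow Y\to U'$ between discs is \emph{admissible} if $Y=U'\times D^m$, the right leg is the projection, and the partial derivatives of $W$ relative to $S$ are small. It is a \emph{generating function} if moreover the span has the form $U\leftarrow U\times U'\times D^m\to U'$. We then write it as $W(q,q',\theta)$ and call the $\theta_i$ \emph{extra variables}.
\end{dfn}

Admissible $1$-morphisms include the isomorphisms of discs, and are closed under composition and tensor product. Let $\sD^\adm(S)$ be their $2$-full image in $\sD(S)$ (Section \ref{sec:apploc}). The composite of two generating functions is $W(q,q',\theta)+W'(q',q'',\theta')$, with $q'$ added to the extra variables.

Let $e=p\cdot(q'-q):U\to U$, with extra variables $p$. The locus $\{q=q'\}$, on which $e$ vanishes, projects to $U$. With its dualizing sheaf it defines a $2$-morphism $\eta:\id_U\Rightarrow e$.

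\begin{lmm}\label{lmm:unit}
For a generating function $W$, the whiskerings $W\circ\eta$ and $\eta\circ W$ are invertible.
\end{lmm}

\begin{proof}
We have $W\circ e=W(q+x,q',\theta)+p\cdot x$, with extra variables $\theta,x,p$. Write $W(q+x,q',\theta)=W(q,q',\theta)+x\cdot a$. Since $a$ is small, $y=p+a$ is a change of coordinates. It identifies $W\circ e$ with $W+x\cdot y$, and $W\circ\eta$ with $1_W\otimes A_x^{\otimes n}$. The other case is symmetric.
\end{proof}

\begin{prp}\label{prp:Q}
There is a sheaf $\sQ$ of symmetric monoidal $3$-categories on $\sF$, with symmetric monoidal functors $\sD^\adm(S)\to\sQ(S)$ natural in $S$, such that:
\begin{enumerate}
\item Locally every object is a disc and every $1$-morphism is a generating function. The identity is $e$.
\item The $2$-morphisms between generating functions are given by \eqref{eq:hom}.
\item There is a symmetric monoidal map $\sQ\to B^2\cI$ which records the constant $c$ in \eqref{eq:hom}.
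\item The sheaf of groups $\Gm$ acts on $\sQ$. An element $t$ sends $W$ to $tW$ and $\beta$ to $t^{\pm1}\beta$.
\end{enumerate}
\end{prp}

\begin{proof}
Mark a $2$-morphism $E$ of $\sD^\adm(S)$ if $E\circ e$ is invertible. By Lemma \ref{lmm:unit} it is equivalent that $E\circ W$ be invertible for every composable generating function $W$. If $K$ is admissible then $K\circ e$ is a generating function. So the marked class is stable under whiskering on both sides. It is also stable under vertical composition, and under tensor products because $e\otimes e=e$. Localize at it by Lemma \ref{lmm:loc}.

To compute the result, consider the endofunctor $R=-\circ e$ of the $2$-category of morphisms $U\to U'$, with the transformation $\id\to R$ given by $\eta$. By Lemma \ref{lmm:unit}, the components of this transformation are marked, and they are invertible on generating functions. So a functor that inverts the marked class is recovered from its restriction to generating functions by composing with $R$, and every functor on generating functions arises in this way. The localized $2$-category is therefore the full subcategory of generating functions.

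Let $\sQ$ be the sheafification in $S$. The right side of \eqref{eq:hom} is already a sheaf by (I1), so (1) and (2) hold (Section \ref{sec:appsheaf}). For (3), apply the naturality in Proposition \ref{prp:pp} to $\sC_S\to*$ and the boundary map $\sP_S\to B^2\cI(S)$. The target is a groupoid, so the resulting functor passes through the localizations. For (4), every step is natural in automorphisms of $\widehat{\mathbb G}_a\times S$, and $\beta$ spans the tangent line of this group.
\end{proof}

\subsection{Stationary phase}

\subsubsection{The classical part}

A \emph{Lagrangian} in a symplectic disc over $S$ is a closed formal subscheme which is locally a disc of half the dimension, and on which the relative form vanishes.

\begin{dfn}
A generating function $W(q,q',\theta)$ is \emph{nondegenerate} if the relative differentials of the $\partial W/\partial\theta_i$ are independent at every closed point.
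\end{dfn}

In that case $\Lambda_W=\{\partial_\theta W=0\}$ is locally a disc, and $(q,-\partial_qW,q',\partial_{q'}W)$ embeds it as a Lagrangian in $\overline V\times V'$ \cite[Section 3.1]{Ho}. For example $\Lambda_e$ is the diagonal. In one variable, $qq'$ generates the rotation $(q,p)\mapsto(-p,q)$. It is invertible in $\sQ$, because its composites with $-qq'$ are isomorphic to $e$. A \emph{Legendre transform} is a tensor product of copies of $qq'$ and $e$.

\begin{lmm}\label{lmm:cl}
\begin{enumerate}
\item A composite $W'\circ W$ is nondegenerate if and only if $W$ and $W'$ are nondegenerate and the fibre product $\Lambda_W\times_{V'}\Lambda_{W'}$ is transverse. This fibre product is then $\Lambda_{W'\circ W}$.
\item For a Lagrangian $\Lambda\subset\overline V\times V'$ there are, locally, Legendre transforms $F,F'$ and a generating function $f(q,q')$ without extra variables such that $\Lambda_{F'}\circ\Lambda\circ\Lambda_F=\Lambda_f$. In particular $\Lambda$ is locally of the form $\Lambda_W$.
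\item If $\Lambda_W=\Lambda$, then locally a change of the extra variables takes $F'\circ W\circ F$ to $f+\sum\theta_i^2$ modulo $\cI(S)$.
\end{enumerate}
\end{lmm}

\begin{proof}
These facts are classical, and their proofs work for power series over $\cO(S)$. In (1), both conditions say that the equations $\partial_\theta W=0$, $\partial_{\theta'}W'=0$ and $\partial_{q'}(W+W')=0$ are independent. For (2), a Lagrangian subspace is transverse to some coordinate Lagrangian. So after rotating some coordinates, $\Lambda$ is the graph of a closed relative $1$-form near a given point of $S$, and this form is exact. In (3), the projection $\Lambda_f\to U\times U'$ is an isomorphism, so the Hessian of $F'\circ W\circ F$ in the extra variables is invertible. Apply the Morse lemma with parameters, and diagonalize the quadratic form on an \'etale cover.
\end{proof}

We call the function in (3) the \emph{normal form} of $W$.

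\subsubsection{The categorical part}

For a generating function $(Y,W)$, multiplication on $\omega_Y$ gives a ring map $\mu:\cO(Y)\to\pi_0\End(1_W)$. By construction, whiskering corresponds under $\mu$ to pullback of functions.

\begin{prp}\label{prp:phase}
Let $W$ be nondegenerate.
\begin{enumerate}
\item Locally $\mu$ induces an isomorphism $\cO(\Lambda_W)[\beta^{\pm1}]\cong\pi_*\End(1_W)$, and every automorphism of $W$ is locally $1_W$ or $1_W[1]$.
\item A generating function $W'$ is locally equivalent to $W$ in $\sQ$ if and only if it is nondegenerate, $\Lambda_{W'}=\Lambda_W$, and the two numbers of extra variables have the same parity. Every such equivalence induces the identity of $\cO(\Lambda_W)[\beta^{\pm1}]$.
\end{enumerate}
\end{prp}

\begin{proof}
(1) By Lemma \ref{lmm:der} the map $\mu$ kills $\partial_\theta W$, so it factors through $\cO(\Lambda_W)$. Both claims are unaffected by composing with Legendre transforms, by changing the extra variables, and by adding $\theta^2$. Indeed these operations are invertible and do not change $\Lambda_W$ as a formal scheme. So we may assume $W=f(q,q')$. Then the category \eqref{eq:hom} is $\coprod_c\MF(U\times U',-c)$ with the product $\otimes$, and Lemma \ref{lmm:pic} applies.

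(2) The conditions are sufficient by Lemmas \ref{lmm:cl}(3) and \ref{lmm:kn}. Conversely, let $E:W\Rightarrow W'$ be an equivalence.

Nondegeneracy and parity can be checked at a closed point of $S$, and after composing with Legendre transforms. So for this step let $S$ be a point and let $W=f+\sum\theta_i^2$. Put $g=f-\sum q_i^2-\sum q_i'^2$. Then $\Hom(g,W)$ is $\MF$ of a nondegenerate quadratic form. By Lemma \ref{lmm:kn} it is $\MF(*,0)$ or $\MF(D^1,\theta^2)$, according to the parity of the number of variables. Each of these is the category of modules over a graded field, and only in the second is every object isomorphic to its shift.

The equivalent category $\Hom(g,W')$ is $\MF$ of $W'-g$. The residue field is a compact object of it. Its graded endomorphism ring is the Clifford algebra of the Hessian of $W'-g$ over $\CC[\beta^{\pm1}]$, as one reads off from its Koszul stabilization \cite{Dy}. This ring must be a matrix algebra over a graded field, so it has no nonzero nilpotent graded ideal. Hence the Hessian is invertible. It follows that $W'$ is nondegenerate and that the parities agree.

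Now return to a general $S$. By (1), $E$ locally induces an isomorphism $\cO(\Lambda_W)\cong\pi_0\End(E)\cong\cO(\Lambda_{W'})$ of $\cO(S)$-algebras. Both maps to $\pi_0\End(E)$ are given by multiplication on $E$. The isomorphism therefore matches the functions $q$ and $q'$ on the two sides. By Lemma \ref{lmm:der}, $\partial_q(W'-W)$ and $\partial_{q'}(W'-W)$ act by zero on $E$, so it also matches $p$ and $p'$. Both rings are separated for the ideal generated by these coordinates. Hence the two maps from $\cO(S)[[q,p,q',p']]$ agree, which proves the remaining claims.
\end{proof}

\subsection{Equivalences, duals and polarizations}

\begin{crl}\label{crl:aut}
A generating function is invertible if and only if it is nondegenerate and its Lagrangian is the graph of a symplectomorphism. For a disc $U$ of dimension $n$, the nonzero homotopy sheaves of $\Aut_\sQ(U)$ are
\[
\pi_0=G\times\ZZ/2,\qquad\pi_1=\ZZ/2,\qquad\pi_2=\cO_V^\times,\qquad\pi_{2j+2}=\cO_V\,\beta^{-j}\quad(j\geq1).
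\]
The factor $\ZZ/2$ of $\pi_0$ is the \emph{parity} $m+n$, where $m$ is the number of extra variables. The group $\pi_0$ acts on the other homotopy sheaves through the action of $G$ on $V$.
\end{crl}

\begin{proof}
Suppose $W'$ is inverse to $W$. By Proposition \ref{prp:phase}(2) and Lemma \ref{lmm:cl}(1), both are nondegenerate and both composites of their Lagrangians are diagonals. So $\Lambda_W$ submerses onto $V$ and onto $V'$. Its dimension is $n+n'$, so it is a graph.

Conversely, if $\Lambda_W$ is a graph, choose locally a generating function for the inverse graph, adding $\theta^2$ if the parity requires it. Both composites are locally equivalent to $e$, and invertibility is a local property.

The homotopy sheaves now follow from Proposition \ref{prp:phase}. The action of $W$ is obtained by comparing the two whiskerings $\End(1_e)\to\End(1_W)$. On homotopy groups these are the pullbacks along the two projections $\Lambda_W\to V$.
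\end{proof}

Thus an object $\fu\in\sQ(\sY)$, for any sheaf $\sY$ on $\sF$, has an underlying bundle of symplectic discs $V(\fu)\to\sY$ and a parity torsor under $\ZZ/2$. Both are compatible with tensor products. Call a $1$-morphism $K:\fu\to\fu'$ \emph{regular} if it is locally a nondegenerate generating function. By Lemma \ref{lmm:cl}, Proposition \ref{prp:phase} and Corollary \ref{crl:aut}, this does not depend on the local trivializations, and $K$ has a well-defined Lagrangian
\[
\Lambda(K)\subset\overline{V(\fu)}\times_\sY V(\fu').
\]

\begin{lmm}\label{lmm:dual}
Every $\fu\in\sQ(\sY)$ has a dual. The evaluation and coevaluation are regular, and their Lagrangians are the graph of an isomorphism $V(\fu^\vee)\cong\overline{V(\fu)}$. Every regular $1$-morphism has regular left and right adjoints, with the transposed Lagrangian.
\end{lmm}

\begin{proof}
Duals and adjoints are unique, so all claims are local. Read $p\cdot(q_2-q_1)$ as a morphism $U\times U\to\one$ and as a morphism $\one\to U\times U$. Its Lagrangian is the graph of $(q,p)\mapsto(q,-p)$. The two snake composites are transverse and generate the diagonal, so they are invertible. Hence $U$ is self-dual.

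In $\Span_2(\sC_S;\sP_S)$ the reversed span with the function $-W$ is left and right adjoint to $(Y,W)$ \cite{Hau}. Equipping $2$-morphisms with dualizing sheaves carries these adjunctions to $\sD(S)$. If $W$ is a generating function then so is its reverse, and the adjunctions pass to $\sQ$.
\end{proof}

\begin{lmm}\label{lmm:pol}
A bundle of symplectic discs with a Lagrangian foliation is $V(\fu)$ for a canonical object $\fu$, whose parity torsor is trivial. A Lagrangian transverse to the leaves is $\Lambda(K)$ for a canonical regular $K:\one\to\fu$.
\end{lmm}

\begin{proof}
Locally there are Darboux charts in which the leaves are the fibres of $V\to U$. Two such charts differ by the cotangent lift of an automorphism of $U$ and a translation by $dh$, where $h\in\cI(U)/\cI(S)$ has small derivatives. These pairs are exactly the admissible automorphisms of $U$ in $\Span_1(\sC_S;\sP_S)$. They form a discrete group, which therefore acts on $U$ in $\sQ$, and their parity is even. A transverse Lagrangian is the graph of $df$ for a unique $f\in\cI(U)/\cI(S)$. The spans $(U,f):\one\to U$ have no automorphisms in $\Span_1$ and correspond under changes of chart. So they glue as well.
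\end{proof}

\section{Construction of the Rozansky--Witten $3$-category}\label{sec:global}

We now apply the push-pull construction a second time, to spans of schemes with local systems in $\sQ$ over their de Rham prestacks. We then identify the $2$-morphisms by comparison with a polarized model.

\subsection{Push-pull spans over de Rham prestacks}

\begin{lmm}\label{lmm:dr}
On the category $\mathrm{Sch}$ of schemes, with the usual proper maps, the map of presheaves $\sQ(T_\dR)\to(B^2\cI)(T_\dR)$ satisfies Assumption \ref{ass:pp}. Two parallel $1$-morphisms have at most one label.
\end{lmm}

\begin{proof}
Locally embed $T$ in $\Af^r$, with completion $\widehat T$. Then $T_\dR$ is the colimit of the \v Cech nerve of $\widehat T\to T_\dR$, both as a prestack and as a sheaf on $\sF$. The terms of this nerve are the completions of the $(\Af^r)^k$ along $T$.

Labels are the sections of an $\cI$-torsor on $T_\dR$. An element of $\cI(T_\dR)$ gives a small function on $\widehat T$ with zero differential, so it vanishes. This proves uniqueness.

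Let $g:T'\to T$ be proper, and let $K_1,K_2$ be parallel $1$-morphisms over $T_\dR$ with a label. Take $S\to T_\dR$ so small that $K_1$ and $K_2$ are generating functions over $S$. The labelled $2$-morphisms over $S$ form a category $\MF(Y_{12},W)$. Put $S'=S\times_{T_\dR}T'_\dR$. By the first paragraph applied to $T'$, the prestack $S'$ is locally the colimit of a simplicial object of $\sF$. So by (I1) the labelled $2$-morphisms over $S'$ form $\MF(Y_{12}\times_SS',W)$.

The map $S'\to S$ is proper on reduced schemes. By (I2), restriction from $S$ to $S'$ has a left adjoint that commutes with change of $S$. These left adjoints assemble, in the limit over $S$, to a left adjoint $g_\sharp$ of $g^*$ satisfying base change. Finally, composing or tensoring with a fixed cell is locally a sequence of pullbacks, pushforwards and tensor products with objects defined over $S$. Each of these commutes with $g_\sharp$ by (I2).
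\end{proof}

We obtain a symmetric monoidal $3$-category $\PP(\mathrm{Sch};\sQ)$. An object is a scheme $X$ with $\fu\in\sQ(X_\dR)$. A $1$-morphism is a span $X\leftarrow L\to X'$ with $K:\fu\to\fu'$ in $\sQ(L_\dR)$.

\subsection{Quantized varieties and correspondences}

Let $X$ be a symplectic variety. For $S\to X_\dR$, the fibre product $X\times_{X_\dR}S$ is the completion of $X\times S$ along the graph of $S_\red\to X$. By the formal Darboux theorem it is locally isomorphic to $V$. So $X\to X_\dR$ is a bundle of symplectic discs.

By a \emph{Lagrangian correspondence} we mean a Lagrangian immersion $L\to\overline X\times X'$ of a variety. Then $L\to L_\dR$ is a Lagrangian in the pullback of the bundle $\overline X\times X'$ to $L_\dR$.

\begin{dfn}\label{dfn:quant}
A \emph{quantization} of $X$ is an object $\fu\in\sQ(X_\dR)$ with $V(\fu)\cong X$ over $X_\dR$. A \emph{quantization} of a Lagrangian correspondence $L$ from $(X,\fu)$ to $(X',\fu')$ is a regular $K:\fu\to\fu'$ in $\sQ(L_\dR)$ with $\Lambda(K)=L$.
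\end{dfn}

The isomorphism $V(\fu)\cong X$ is unique, since $X$ is reduced. Quantized varieties and correspondences are closed under tensor products. By Corollary \ref{crl:aut}, the equivalences between quantized varieties in $\Span_1(\mathrm{Sch};\sQ)$ are quantized graphs. So quantized varieties and finite composites of quantized correspondences form a symmetric monoidal subcategory of $\Span_1(\mathrm{Sch};\sQ)$.

\begin{dfn}
$\RW$ is the $2$-full image of this subcategory in $\PP(\mathrm{Sch};\sQ)$.
\end{dfn}

\subsection{The categories of $2$-morphisms}

Let $(L_1,K_1)$ and $(L_2,K_2)$ be parallel $1$-morphisms $X\to X'$ of $\RW$, and put $Z=L_1\times_{X\times X'}L_2$. For $T\to Z$ let
\[
\sH(T)=\Hom_{\sQ(T_\dR)}(K_1,K_2).
\]
This is an \'etale sheaf. Its value is empty if $T$ has no label, and is a presentable $\CC[\beta^{\pm1}]$-linear category otherwise.

We need the following known exactness statement; compare \cite{BBJ}.

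\begin{lmm}\label{lmm:exact}
Let $B\in\sF$ and let $\alpha$ be a closed $1$-form on $B$ that vanishes at every closed point. Then $\alpha=df$ for a small function $f$.
\end{lmm}

\begin{proof}
Choose a proper hypercover $B_\bullet\to B_\red$ by smooth schemes. The de Rham complex of $B$ computes the Betti cohomology of $B_\red$ \cite{Har}. By cohomological descent, $\Omega^\bullet(B)\to R\Gamma(B_\bullet,\Omega^\bullet)$ is a quasi-isomorphism. It sends $\alpha$ to zero, so $\alpha=df$. The function $f$ is locally constant on $B_0$, hence on $B_\red$. Subtract these constants.
\end{proof}

\begin{prp}\label{prp:localmf}
Locally on $Z$ there is an equivalence of sheaves $\sH\simeq\MF(B,f)$, where $B\in\sF$, $B_\red=Z_\red$, and $f$ is a small function with critical locus $Z$.
\end{prp}

\begin{proof}
\emph{Reduction to two Lagrangians.} By Lemma \ref{lmm:dual} we may assume that the source is $\one$; call the target $\fu$. Each $K_i$ is a composite of quantized correspondences, so it has the form $(\id\otimes\ev_i)\circ\widetilde K_i$. Here $\widetilde K_i$ is regular and quantizes the product of the correspondences, and $\ev_i$ contracts the intermediate objects. Since $\ev_1$ and $\ev_2$ act on different tensor factors, taking mates gives
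\[
\Hom(K_1,K_2)\simeq\Hom\big(\widetilde K_1\otimes\ev_2^{L},\ \widetilde K_2\otimes\ev_1^{R}\big)
\]
in $\sQ(T_\dR)$, naturally in $T\to Z$. By Lemma \ref{lmm:dual} the left and right adjoints $\ev_2^L$ and $\ev_1^R$ quantize diagonals. So the two morphisms on the right quantize Lagrangian immersions into a product of symplectic varieties, and the fibre product of these immersions is again $Z$. We may therefore assume that $L_1$ and $L_2$ are Lagrangian immersions into a single $X$.

\emph{A polarization.} Replace $Z$ by a small affine scheme \'etale over it. Put
\[
\widehat X=X\times_{X_\dR}Z_\dR,\qquad B=L_1\times_{L_{1,\dR}}Z_\dR.
\]
Both lie in $\sF$, because $Z$ is unramified over $X$ and over $L_1$. Choose a Lagrangian complement to $TB$ in $T\widehat X|_B$ that is transverse to $L_2$. Formal smoothness identifies $\widehat X$ with the completion of $T^*B$ along $Z$, compatibly with this splitting. Moser's argument converges adically and makes the identification symplectic, without changing it to first order along $B$. Now $L_2$ is the graph of a closed $1$-form with zero scheme $Z$. By Lemma \ref{lmm:exact} this form is $df$ with $f$ small.

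Lemma \ref{lmm:pol} gives an object $\fu'$ over $Z_\dR$ with $V(\fu')=\widehat X$, and $1$-morphisms $K_1',K_2'$ given by the functions $0$ and $f$ on the bundle of discs $B\to Z_\dR$. The function $f$ provides a label. By \eqref{eq:hom} and (I1),
\begin{equation}\label{eq:polhom}
\Hom(K_1',K_2')=\lim_{S\to Z_\dR}\MF(B\times_{Z_\dR}S,f)=\MF(B,f).
\end{equation}

\emph{Comparison.} Consider the sheaf over $Z_\dR$ of equivalences $\fu\simeq\fu'$ that induce the identity of $\widehat X$. By Corollary \ref{crl:aut} it is locally nonempty. By the same corollary and Section \ref{sec:appsheaf}, the obstructions to a section lie in
\[
H^1(\widehat X,\ZZ/2),\quad H^2(\widehat X,\ZZ/2),\quad H^3(\widehat X,\Gm),\quad H^{2j+3}(\widehat X,\cO)\quad(j\geq1).
\]
The first three die on \'etale covers of $Z$, and the remaining groups vanish because $\widehat X$ is affine. So locally $\fu\simeq\fu'$. Add $\theta^2$ to $K_i'$ if its parity differs from that of $K_i$. The same argument, with Proposition \ref{prp:phase}, then gives $K_i\simeq K_i'$ locally. Adding squares to $f$ does not change its critical locus.
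\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
(a$'$) Only duality remains to be shown. By Lemma \ref{lmm:dual}, $(X,\fu^\vee)$ quantizes $\overline X$. The evaluation and coevaluation of $\fu$ quantize the diagonal, read as a span between $X\times X$ and a point. The snake composites lie over the identity span of $X$, where they are the snake composites of $\fu$.

(b$'$) By Proposition \ref{prp:localmf} labels exist locally on $Z$. They are unique, so they glue, and every $T\to Z$ has exactly one. Proposition \ref{prp:pp} then identifies the category of $2$-morphisms with the colimit of $\sH(T)$ over the $T\to Z$ that are proper over $L_1$. Taking images shows that the closed subschemes of $Z$ are cofinal among these, and they form a filtered poset. For a closed embedding $g$, the functor $g_\sharp$ is fully faithful by base change; its image consists of the sections supported on that subscheme. This gives the stated description.

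For $T^*M$ use Lemma \ref{lmm:pol}. As in \eqref{eq:polhom}, the left side of \eqref{eq:cot} is $\MF(B,f)$. Here $B$ is the completion of $M$ along the critical locus of $W_2-W_1$, and $f$ is $W_2-W_1$ minus its critical values. Matrix factorizations are supported on the critical locus, so this is the right side.

(c$'$) The first claim is Lemma \ref{lmm:cl}(1). For the second, let $E_{12}$ and $E_{23}$ be supported on $T_{12}$ and $T_{23}$. Let $a$, $b$ and $h$ be the maps from $T_{12}\times_{L_2}T_{23}$ to $T_{12}$, to $T_{23}$ and to $L_1\times_{X\times Y}L_3$. Proposition \ref{prp:pp} gives
\begin{equation}\label{eq:pushpull}
E_{23}\circ E_{12}=h_\sharp(b^*E_{23}\circ a^*E_{12}).
\end{equation}
The inner composition is that of $\sQ$. Locally it tensors matrix factorizations and pushes forward along the middle extra variables. Horizontal composition has the same form.
\end{proof}

For $M=\Af^1$, formula \eqref{eq:cot} assigns $\MF(\Af^1,q^{k+1})$ to the zero section and the graph of $d(q^{k+1})$. This is the example in which \cite{R1} observes that $\mathscr{CRW}$ departs from the prediction.

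\section{Existence of quantizations}\label{sec:exist}

Quantizing a variety or a Lagrangian is a lifting problem, and we solve it universally over classifying stacks. Fix $n\geq1$.

Throughout this section we restrict sheaves to the subsite of $\sF$ of objects with smooth reduced scheme. This does not change their sections over $X_\dR$ for a variety $X$. Indeed $X_\dR$ is the colimit of the \v Cech nerve of an affine cover of $X$, and the terms of this nerve lie in the subsite.

\subsection{Cohomology of formal symplectomorphisms}

Let $G^+$ be the group of pairs $(\phi,s)$, where $\phi$ is an automorphism of $V$, $s\in\Gm$, and $\phi^*\omega=s^2\omega$. Let $P\subset G$ be the stabilizer of the Lagrangian $U=\{p=0\}$. Let $\rho:V/G^+\to BG^+$ be the universal disc, and let $\cO(w)$ be the line bundle given by the character $s^w$.

\begin{lmm}\label{lmm:coh}
\begin{enumerate}
\item With constant torsion coefficients, $BG^+$, $BG$ and $BP$ have the cohomology of $B(\Sp_{2n}\times\Gm)$, $B\Sp_{2n}$ and $B\GL_n$ respectively.
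\item $H^i(BG^+,\rho_*\cO(w))=0$ for $i>|w|$.
\item $H^i(BG^+,\rho_*(\Gm\otimes\QQ))=0$ for $i\geq2$. Likewise $H^i(-,\Gm\otimes\QQ)$ vanishes for $i\geq2$ on $B\GL_n$ and on every variety.
\end{enumerate}
\end{lmm}

\begin{proof}
The three groups act transitively on the discs $V$, $V$ and $U$. In each case the stabilizer of the origin is $N\rtimes H$, where $H$ is the reductive group named in (1) and $N$ is pro-unipotent. The exponential identifies $N$ with a product of finite-dimensional representations of $H$. By \eqref{eq:shapiro} we must compute the cohomology of $B(N\rtimes H)$. For this we use the descent spectral sequence of $BH\to B(N\rtimes H)$,
\[
E_1^{k,l}=H^l(N^k/H,M)\Longrightarrow H^{k+l}(B(N\rtimes H),M).
\]

(1) Scalar multiplication contracts $N^k$ by an $H$-equivariant $\Af^1$-homotopy. So $B(N\rtimes H)$ and $BH$ have the same cohomology for any $M$ whose cohomology is $\Af^1$-invariant on the site. Constant torsion sheaves have this property.

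(2) Here $N=\prod_{d\geq1}N_d$, where $N_d$ is the space of Hamiltonians of degree $d+2$. The central $\Gm\subset H$ dilates $V$. Up to inverting it, it acts on $N_d$ with weight $d$. Let $r$ be the projection of $N^k$ onto its factors with $d\leq|w|$. Define $h:\Af^2\times N^k\to N^k$ on the factors of weight $d$ by
\[
h(t,u,y)_d=\begin{cases}t^dy_d&d\leq|w|,\\ u\,t^{d-|w|-1}y_d&d>|w|.\end{cases}
\]
Give $(t,u)$ the weights $(1,|w|+1)$. Then $h$ descends to a map $\Af^2/\Gm\times N^k/H\to N^k/H$, which pulls $\cO(w)$ back to $\cO(w)\boxtimes\cO(w)$. The cohomology of the source is
\[
\Gamma(\Af^2/\Gm,\cO(w))\otimes H^*(N^k/H,\cO(w)),
\]
and the first factor is zero or spanned by $t^{|w|}$. So the restrictions to $(t,u)=(1,1)$ and $(1,0)$ agree. That is, $r^*$ is the identity on $H^*(N^k/H,\cO(w))$.

The map $r$ factors through a finite-dimensional representation of the reductive group $H$. Hence $E_1^{k,l}=0$ for $l>0$, and $E_1^{k,0}$ consists of polynomials of weight $|w|$. A normalized cochain vanishes when any of its $k$ arguments is zero, so its monomials have weight at least $k$. The normalized complex therefore vanishes in degrees above $|w|$.

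(3) On a variety, $H^i(-,\Gm)$ is torsion for $i\geq2$ \cite{Gr}, which is the last claim. For $H=\GL_n$ or $\Sp_{2n}\times\Gm$, the variety $H^k$ has trivial Picard group and unit group $\CC^\times\times\ZZ^k$. The normalized complex of these unit groups lies in degrees at most $1$. So $H^i(BH,\Gm\otimes\QQ)=0$ for $i\geq2$.

On our site $\Gm\otimes\QQ$ is an extension of $S\mapsto(\Gm\otimes\QQ)(S_\red)$ by $1+\cI\cong\cI$. The quotient has $\Af^1$-invariant cohomology, because $S_\red$ is smooth, so the argument of (1) applies to it. The argument of (2) with $w=0$ applies to $\cI$. Thus $B(N\rtimes H)$ and $BH$ have the same cohomology with coefficients in $\Gm\otimes\QQ$.
\end{proof}

\subsection{Even quantizations}

Let $\sE$ be the classifying stack of the automorphisms of $U$ of even parity. It maps to $BG$. An \emph{even quantization} of $X$ is a lift to $\sE$ of the map $X_\dR\to BG$ that classifies $X\to X_\dR$.

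\begin{lmm}\label{lmm:even}
If $X$ has a quantization, then it has an even one.
\end{lmm}

\begin{proof}
Over a point, $B\Aut(\one)$ is an infinite loop space with $\pi_1=\pi_2=\ZZ/2$ and $\pi_3=\CC^\times$, whose higher homotopy groups are complex vector spaces. Its first $k$-invariant is a stable operation of degree $2$ applied to a class of degree $1$, so it vanishes. Also $H^4(B\ZZ/2,\CC^\times)=0$ and $H^{>0}(B\ZZ/2,\CC)=0$. Hence the parity map $B\Aut(\one)\to B\ZZ/2$ has a section. So every $\ZZ/2$-torsor on $X_\dR$ is the parity torsor of an object of dimension zero. Tensor the given quantization with the object that has the same parity torsor.
\end{proof}

Let $s\in\Gm$ act on $\sQ$ through $t=s^2$ in Proposition \ref{prp:Q}(4). The Lagrangian of $tW$ is obtained from that of $W$ by $(q,p)\mapsto(q,tp)$. So the quotient $\sE^+=\sE/\Gm$ maps to $BG^+$, and $\sE=\sE^+\times_{BG^+}BG$. By Proposition \ref{prp:phase} and Corollary \ref{crl:aut}, the fibres of $\sE^+\to BG^+$ are simply connected, and their nonzero homotopy sheaves are
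\begin{equation}\label{eq:pi}
\pi_2=\ZZ/2,\qquad\pi_3=\rho_*\Gm,\qquad\pi_{2j+3}=\rho_*\cO(\pm2j)\quad(j\geq1).
\end{equation}
The sign will not matter.

Let $\sE_2^+$ be the first nontrivial stage of the relative Postnikov tower. Since $H^3(BG^+,\ZZ/2)=0$, we may fix an identification
\[
\sE_2^+\simeq BG^+\times K(\ZZ/2,2).
\]
It restricts to $\sE_2\simeq BG\times K(\ZZ/2,2)$. This restriction is unique up to homotopy, because $H^2(BG,\ZZ/2)=0$. Let $x\in H^2(\sE,\ZZ/2)$ be the class given by the second factor. Its pullback to $X$ is the \emph{invariant} of an even quantization.

\subsection{Lagrangians}

Let $\fu$ be classified by a map $\sY\to\sE$, and let $\Lambda\subset V(\fu)$ be a Lagrangian. Consider the regular $K:\one\to\fu$ with $\Lambda(K)=\Lambda$ and an even number of extra variables. By Lemma \ref{lmm:cl} and Proposition \ref{prp:phase}, the $1$-truncation of the sheaf that they form is a $\ZZ/2$-gerbe on $\sY$.

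\begin{lmm}\label{lmm:maslov}
The class of this gerbe is $x+c_1(\Lambda)$.
\end{lmm}

\begin{proof}
The universal case is $\sY=\sE\times_{BG}BP$. By Lemma \ref{lmm:coh}(1) its group $H^2(-,\ZZ/2)$ is spanned by $x$ and $c_1$, so the class is $ax+bc_1$ with $a,b\in\ZZ/2$. The generator $1_e[1]$ of $\pi_2$ acts on $K$ by $1_K[1]$, which generates the automorphism group of $K$ in the gerbe. Hence $a=1$.

To find $b$, take the constant object $U$ over $\mathbb P^1$, so that $x=0$. On the charts with coordinates $z$ and $z'=1/z$, consider
\[
W_0=zq_1^2,\qquad W_\infty=2q_1\theta-z'\theta^2+\vartheta^2.
\]
Both generate the family of Lagrangians $\{p_1=2zq_1,\ p_2=\dots=p_n=0\}$, whose first Chern class is odd. On the overlap,
\[
W_\infty=W_0+\vartheta^2-z'(\theta-zq_1)^2.
\]
By Lemma \ref{lmm:kn}, each of the two isotropic lines of the added quadratic form gives an equivalence $W_0\simeq W_\infty$, and the two equivalences differ by an odd shift. So the torsor of isomorphisms in the gerbe is the double cover $\sqrt{z'}$. Its image under the Mayer--Vietoris isomorphism $H^1(\Gm,\ZZ/2)\cong H^2(\mathbb P^1,\ZZ/2)$ is nonzero. Hence $b=1$.
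\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
Quantizations of $L$ are the sections of a sheaf over $L_\dR$. By Lemma \ref{lmm:cl} and Proposition \ref{prp:phase}, its $\pi_0$ is a $\ZZ/2$-torsor. Its other nonzero homotopy sheaves are the direct images along $L\to L_\dR$ of $\ZZ/2$, $\Gm$ and $\cO$, in degrees $1$, $2$ and $2j+2$ with $j\geq1$. Section \ref{sec:appsheaf} gives the list of obstructions. On a suitable affine \'etale cover the first three die and the other groups vanish. In the even case, requiring an even number of extra variables trivializes the torsor, and Lemma \ref{lmm:maslov} computes $o_2$.
\end{proof}

\subsection{Varieties}

Let $k\in H^4(\sE_2^+,\rho_*\Gm)$ be the next $k$-invariant of $\sE^+\to BG^+$. We identify the roots of unity with $\QQ/\ZZ$, so that there is an exact sequence of sheaves
\[
0\to\QQ/\ZZ\to\Gm\to\Gm\otimes\QQ\to0.
\]

\begin{prp}\label{prp:k}
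The class $k$ is the image of a class $\tilde k\in H^4(\sE_2^+,\QQ/\ZZ)$ whose restriction to $\sE_2$ is $\frac12(c_2+x^2)$.
\end{prp}

\begin{proof}
The space $K(\ZZ/2,2)$ is rationally acyclic. So Lemma \ref{lmm:coh}(3) gives $H^4(\sE_2^+,\rho_*(\Gm\otimes\QQ))=0$, and $\tilde k$ exists. Since $B\Sp_{2n}$ is $3$-connected, the restriction of $\tilde k$ to $\sE_2$ has the form
\[
r\,c_2+\kappa(x),\qquad r\in\QQ/\ZZ,\quad\kappa\in H^4(K(\ZZ/2,2),\QQ/\ZZ).
\]

The class $\kappa$ gives the first $k$-invariant of the fibre over a point. By the theorem of Eilenberg and Mac Lane, $H^4(K(A,2),A')$ is the group of quadratic functions $A\to A'$. For the double delooping of a braided groupoid of invertible objects, the function is the self-braiding. The self-braiding of the shifted unit $1_e[1]$ is $-1$. Hence $\kappa(x)=\frac12x^2$.

By Lemma \ref{lmm:pol}, the map $B\GL_n\to BG$ lifts to $\sE$, and the zero section is quantized for this lift. Lemma \ref{lmm:maslov} shows that $x$ pulls back to $c_1$. The class $k$ pulls back to zero, because the lift exists. Evaluating functions at the origin and using Lemma \ref{lmm:coh}(3), we see that $\tilde k$ pulls back to zero as well. The sum of the standard representation and its dual has second Chern class $2c_2-c_1^2$. Therefore
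\[
r(2c_2-c_1^2)+\tfrac12c_1^2=0\quad\text{in }H^4(B\GL_n,\QQ/\ZZ).
\]
The coefficient of $c_1^2$ gives $r=\frac12$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
By Lemma \ref{lmm:even} it suffices to consider even quantizations. The universal class $c_2$ pulls back to $c_2(X)$, and $H^4(X,\QQ/\ZZ)=\Hom(H_4(X,\ZZ),\QQ/\ZZ)$. A class $x\in H^2(X,\ZZ/2)$ determines a lift $X_\dR\to\sE_2$. By Proposition \ref{prp:k}, condition \eqref{eq:anomaly} says that $\tilde k$ pulls back to zero along this lift.

Suppose that $x$ is the invariant of an even quantization. Then $k$ pulls back to zero in $H^4(X,\Gm)$. By Lemma \ref{lmm:coh}(3) the map $H^4(X,\QQ/\ZZ)\to H^4(X,\Gm)$ is injective, so \eqref{eq:anomaly} holds.

For the converse, let $\sB$ be the fibre of $\tilde k:\sE_2^+\to K(\QQ/\ZZ,4)$. The map $\sB\to\sE_2^+$ lifts to the next stage of the Postnikov tower. By \eqref{eq:pi}, the remaining obstructions to lifting it to $\sE^+$ lie in the groups $H^{2j+4}(\sB,\rho_*\cO(\pm2j))$ with $j\geq1$.

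The map $\sB\to BG^+$ is a composite of two locally trivial fibrations with fibres $K(\QQ/\ZZ,3)$ and $K(\ZZ/2,2)$. These are rationally acyclic, so
\[
H^{2j+4}(\sB,\rho_*\cO(\pm2j))=H^{2j+4}(BG^+,\rho_*\cO(\pm2j))=0
\]
by Lemma \ref{lmm:coh}(2). Hence there is a lift $\sB\to\sE^+$. If $x$ satisfies \eqref{eq:anomaly}, then $X_\dR\to\sE_2\to\sE_2^+$ factors through $\sB$, and so it lifts to $\sE^+$. Since it lies over $BG$, it lifts to $\sE$. This is an even quantization with invariant $x$.
\end{proof}

\subsection{Examples}\label{sec:examples}

If $F\subset TX$ is a Lagrangian subbundle, integrable or not, then $c_2(X)=2c_2(F)-c_1(F)^2$ and we may take $x=c_1(F)$. This covers symplectic abelian varieties and twisted cotangent bundles.

A connected symplectic surface is a K3 surface, an abelian surface, or has $H_4=0$. In each case we may take $x=0$. By Theorem \ref{thm:C}, every smooth curve in it can then be quantized.

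For the Hilbert square of a K3 surface, $c_2=24\gamma-3\delta^2$, where $\gamma$ is the class of the subschemes through a fixed point and $2\delta$ is the exceptional divisor; see \cite{AH}. So we may take $x=\delta$.

Finally, let $\widetilde M=\Sp_4/\Sp_2$, a principal $\Sp_2$-bundle over $M=\Sp_4/(\Sp_2\times\Sp_2)$. Let $X$ be the Hamiltonian reduction of $T^*\widetilde M\times\CC^2$ by $\Sp_2$. It is a torsor under $T^*M$ over the associated vector bundle $E\to M$ of rank $2$. Thus $X\simeq M\simeq S^4$, and $E$ is the Hopf bundle. We have $H^2(X,\ZZ/2)=0$, while $c_2(X)=2c_2(M)+c_2(E)$ is odd. So this variety has no quantization.

\appendix

\section{Higher categorical background}\label{sec:app}

We collect the formal arguments used above. We pass freely between Segal spaces and iterated enrichment \cite{GH}, and enlarge the universe when necessary.

\subsection{Images and localizations}\label{sec:apploc}

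Let $\mathscr A\to\sD$ be a symmetric monoidal functor from a $1$-category to a $3$-category. Its \emph{$2$-full image} has the objects and $1$-morphisms of $\mathscr A$, with the categories of $2$-morphisms taken from $\sD$. It is obtained by pulling back the Segal space of $\sD$ to the objects and $1$-morphisms of $\mathscr A$ and completing. Both operations preserve products, so the result is symmetric monoidal.

\begin{lmm}\label{lmm:loc}
Let $\sD$ be a symmetric monoidal $3$-category and $k\in\{2,3\}$. Let $\Sigma$ be a class of $k$-morphisms that contains the invertible ones and is closed under equivalence, all compositions and tensor products. There is a symmetric monoidal functor $\sD\to\sD[\Sigma^{-1}]$, natural in $(\sD,\Sigma)$ and essentially surjective on objects and on $1$-morphisms, which replaces each $(4-k)$-category of morphisms between parallel $(k-2)$-cells by its localization at $\Sigma$.
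\end{lmm}

\begin{proof}
Let $\sV$ be the category of $(4-k)$-categories. Let $\sV^+$ be the category of these with a class of marked $1$-morphisms that contains the equivalences and is closed under composition. The forgetful functor $\sV^+\to\sV$ preserves products and is a monomorphism on mapping spaces. So $\Sigma$ lifts $\sD$ to a commutative monoid in $(k-1)$-fold $\sV^+$-enriched categories. The localization functor $\sV^+\to\sV$ preserves finite products, because $\sV$ is cartesian closed and invertibility of a natural transformation is checked objectwise. Now change the enrichment along this functor.
\end{proof}

\subsection{Push-pull spans with higher local systems}

Let $\sC$ be a category with finite limits and a class of \emph{proper} maps. We require that this class contain the equivalences, be stable under composition and base change, and contain $g$ whenever it contains $hg$. Let $\sL\to\sP$ be a map of presheaves of symmetric monoidal $3$-categories on $\sC$, where $\sP$ takes values in groupoids.

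For parallel $1$-morphisms of $\sL(T)$, a \emph{label} is a path $\gamma$ between their images in $\sP(T)$. Write $\sH(T,\gamma)$ for the category of $2$-morphisms lying over $\gamma$.

\begin{ass}\label{ass:pp}
For proper $g:T'\to T$, the functor $g^*:\sH(T,\gamma)\to\sH(T',g^*\gamma)$ has a left adjoint $g_\sharp$. Through the canonical mates, $g_\sharp$ commutes with pullback along any map to $T$, and with composing or tensoring, in any direction, with a fixed cell of $\sL(T)$.
\end{ass}

Haugseng \cite{Hau} constructs a $k$-category $\Span_k(\sC;\sL)$ of iterated spans in which the apex of an $i$-fold span carries an $i$-morphism of $\sL$. Cells compose by taking fibre products and composing in $\sL$. The construction is functorial for left exact functors together with maps of presheaves. It preserves products, so it is symmetric monoidal in our situation.

\begin{prp}\label{prp:pp}
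Under Assumption \ref{ass:pp} there is a symmetric monoidal $3$-category $\PP(\sC;\sL)$ with the objects and $1$-morphisms of $\Span_1(\sC;\sL)$. For parallel $1$-morphisms over spans $L_1,L_2$ from $X$ to $X'$, the category of $2$-morphisms is
\[
\operatorname*{colim}_{(T,\gamma)}\sH(T,\gamma).
\]
The colimit is taken along the functors $g_\sharp$, over the labelled $T\to L_1\times_{X\times X'}L_2$ that are proper over $L_1$. Representatives $(T,\gamma,E)$ compose as in $\Span_2(\sC;\sL)$. The construction is natural for maps of the data that preserve finite limits and proper maps and commute with the $g_\sharp$.
\end{prp}

\begin{proof}
In $\Span_3(\sC;\sL)$ keep the $2$-morphisms whose apex is proper over the source, and the $3$-morphisms whose left leg is invertible. This is a symmetric monoidal subcategory. In it, a category of $2$-morphisms has objects $(T,\gamma,E)$ with $E\in\sH(T,\gamma)$. A map to $(T',\gamma',E')$ is a map $g:(T,\gamma)\to(T',\gamma')$ together with $E\to g^*E'$.

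This category is the cartesian fibration classified by $\sH$. Each $g$ is proper, so it is also a cocartesian fibration, classified by the $g_\sharp$. Mark the cocartesian edges. Composing or tensoring with a fixed cell consists of a pullback to a fibre product followed by an operation of $\sL$. By the assumption it preserves marked edges. Any composite of marked edges factors into edges of this kind, so Lemma \ref{lmm:loc} applies with $k=3$. The localization of a cocartesian fibration at its cocartesian edges is the colimit of the functor that classifies it \cite[Corollary 3.3.4.3]{HTT}.
\end{proof}

\subsection{Sheaves and obstructions}\label{sec:appsheaf}

We sheafify a presheaf of symmetric monoidal $3$-categories levelwise in the Segal model. Sheafification is left exact. So it preserves the Segal and completeness conditions, and commutes with forming the category of $2$-morphisms between given $1$-morphisms. We extend a sheaf $\sQ$ to all sheaves $\sY$ by $\sQ(\sY)=\lim_{S\to\sY}\sQ(S)$.

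The objects of $\sF$ that are \'etale over a given one have uniformly bounded cohomological dimension. Postnikov towers of hypercomplete sheaves therefore converge, and sections of a map to $\sY$ can be built one stage at a time. In our applications the fibrewise $\pi_0$ is trivial or a $\ZZ/2$-torsor, and $\pi_1$ is trivial or $\ZZ/2$. The obstruction at stage $k\geq1$ then lies in $H^{k+1}(\sY,\pi_k)$ \cite[Section 7.2.2]{HTT}.

Finally, let $\rho:\sY'\to\sY$ be a bundle of discs. A disc over $S$ has the same small \'etale site as $S$. Hence $\rho_*$ is exact and preserves constant sheaves, and for every abelian sheaf $M$,
\begin{equation}\label{eq:shapiro}
H^*(\sY,\rho_*M)=H^*(\sY',M).
\end{equation}

\begin{thebibliography}{BDFRT}

\bibitem[AH]{AH} F.~Anella and A.~H\"oring, \emph{Twisted cotangent bundles of hyperk\"ahler manifolds}, arXiv:1906.11528.

\bibitem[BZN]{BZN} D.~Ben-Zvi and D.~Nadler, \emph{Potent categorical representations}, arXiv:2510.07482.

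\bibitem[BK]{BK} R.~Bezrukavnikov and D.~Kaledin, \emph{Fedosov quantization in algebraic context}, Mosc. Math. J. 4 (2004).

\bibitem[BBJ]{BBJ} C.~Brav, V.~Bussi and D.~Joyce, \emph{A Darboux theorem for derived schemes with shifted symplectic structure}, J. Amer. Math. Soc. 32 (2019).

\bibitem[BDFRT]{BDFRT} A.~Braverman, G.~Dhillon, M.~Finkelberg, S.~Raskin and R.~Travkin, \emph{Coulomb branches of noncotangent type}, arXiv:2201.09475.

\bibitem[BCR]{BCR} I.~Brunner, N.~Carqueville and D.~Roggenkamp, \emph{Truncated affine Rozansky--Witten models as extended TQFTs}, Comm. Math. Phys. 400 (2023).

\bibitem[CHS]{CHS} D.~Calaque, R.~Haugseng and C.~Scheimbauer, \emph{The AKSZ construction in derived algebraic geometry as an extended topological field theory}, arXiv:2108.02473.

\bibitem[Dy]{Dy} T.~Dyckerhoff, \emph{Compact generators in categories of matrix factorizations}, Duke Math. J. 159 (2011).

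\bibitem[GR]{GR} D.~Gaitsgory and N.~Rozenblyum, \emph{A study in derived algebraic geometry}, Volumes I and II, Amer. Math. Soc., 2017.

\bibitem[GaH]{GaH} B.~Gammage and J.~Hilburn, \emph{Hypertoric 2-categories $\mathcal O$ and symplectic duality}, arXiv:2310.06172.

\bibitem[GH]{GH} D.~Gepner and R.~Haugseng, \emph{Enriched $\infty$-categories via non-symmetric $\infty$-operads}, Adv. Math. 279 (2015).

\bibitem[Gr]{Gr} A.~Grothendieck, \emph{Le groupe de Brauer II}, in Dix expos\'es sur la cohomologie des sch\'emas, North-Holland, 1968.

\bibitem[Har]{Har} R.~Hartshorne, \emph{On the de Rham cohomology of algebraic varieties}, Publ. Math. IH\'ES 45 (1975).

\bibitem[Hau]{Hau} R.~Haugseng, \emph{Iterated spans and classical topological field theories}, Math. Z. 289 (2018), arXiv:1409.0837.

\bibitem[HHR]{HHR} B.~Hennion, J.~Holstein and M.~Robalo, \emph{Gluing invariants of Donaldson--Thomas type, Part II: Matrix factorizations}, arXiv:2503.15198.

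\bibitem[Ho]{Ho} L.~H\"ormander, \emph{Fourier integral operators I}, Acta Math. 127 (1971).

\bibitem[Kap]{Kap} M.~Kapranov, \emph{Rozansky--Witten invariants via Atiyah classes}, Compositio Math. 115 (1999).

\bibitem[KR]{KR} A.~Kapustin and L.~Rozansky, \emph{Three-dimensional topological field theory and symplectic algebraic geometry II}, arXiv:0909.3643.

\bibitem[KRS]{KRS} A.~Kapustin, L.~Rozansky and N.~Saulina, \emph{Three-dimensional topological field theory and symplectic algebraic geometry I}, arXiv:0810.5415.

\bibitem[Kas]{Kas} M.~Kashiwara, \emph{Quantization of contact manifolds}, Publ. RIMS 32 (1996).

\bibitem[Kn]{Kn} H.~Kn\"orrer, \emph{Cohen--Macaulay modules on hypersurface singularities I}, Invent. Math. 88 (1987).

\bibitem[Kon]{Kon} M.~Kontsevich, \emph{Rozansky--Witten invariants via formal geometry}, Compositio Math. 115 (1999).

\bibitem[HTT]{HTT} J.~Lurie, \emph{Higher topos theory}, Princeton University Press, 2009.

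\bibitem[PS]{PS} P.~Polesello and P.~Schapira, \emph{Stacks of quantization-deformation modules on complex symplectic manifolds}, arXiv:math/0305171.

\bibitem[Pr]{Pr} A.~Preygel, \emph{Thom--Sebastiani and duality for matrix factorizations}, arXiv:1101.5834.

\bibitem[R1]{R1} L.~Riva, \emph{Higher categories of push-pull spans, I: Construction and applications}, arXiv:2404.14597.

\bibitem[R2]{R2} L.~Riva, \emph{Higher categories of push-pull spans, II: Matrix factorizations}, arXiv:2409.00219.

\bibitem[RW]{RW} L.~Rozansky and E.~Witten, \emph{Hyper-K\"ahler geometry and invariants of three-manifolds}, Selecta Math. 3 (1997).

\bibitem[Te]{Te} C.~Teleman, \emph{Coulomb branches for quaternionic representations}, arXiv:2209.01088.

\bibitem[Yiu]{Yiu} E.~Yiu, \emph{Modeling Rozansky--Witten theory with sheaves of categories}, arXiv:2606.04502.

\end{thebibliography}

\end{document}
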